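\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\RR{\mathbb R}
\def\ii{\mathrm{i}}\def\ve{\varepsilon}\def\al{\alpha}\def\be{\beta}
\def\cZ{\mathcal Z}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cT{\mathcal T}
\def\cP{\mathcal P}\def\cD{\mathcal D}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\tr#1{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large\bf String Hypothesis for the Hierarchical Bethe Ansatz}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Bethe equations of the $U_q(\widehat{\mathfrak{gl}}_N)$ chain of
length $L$ at fixed $q>1$ and finite density of roots. We prove that every string
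pattern with vacancy numbers at least $C\log L$ is realized by eigenstates, in the
predicted number and with deviations exponentially small in the least vacancy
number. For the XXZ chain these are all the eigenstates with magnetization at
least $C\log L$. For any $N$ they are almost all the eigenstates of a regular
macroscopic weight. For the isotropic Heisenberg chain we prove the thermodynamic
form of the hypothesis for every sequence of eigenstates with nonzero
magnetization per site.
\end{abstract}

\section{Introduction}

The hierarchical Bethe ansatz reduces the spectral problem for a transfer matrix
to a system of algebraic equations. For $U_q(\widehat{\mathfrak{gl}}_N)$ this
reduction was carried out on the universal level by Frappat, Khoroshkin, Pakuliak
and Ragoucy \cite{FKPR}. To apply it to a long chain one must know what the
solutions look like. The usual answer is the \emph{string hypothesis} of Bethe
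\cite{B}: the roots assemble into vertical arithmetic progressions with real
centres, up to exponentially small errors. It is the basis of the thermodynamics
of Takahashi and Gaudin \cite{T,G} and of the quasiparticle description of
integrable chains.

Without restrictions the hypothesis fails. Other configurations appear just above
the antiferromagnetic ground state \cite{BDV} and, in the isotropic chain, at
large rapidities \cite{EKS,S}. It has long been expected to hold in the presence
of a macroscopic magnetization, see for instance \cite{TW}. The rigorous results
known to us concern real roots \cite{YY,Ko}, finitely many particles on the
infinite line \cite{BCPS}, or the limit $q^{\pm1}\to\infty$ at fixed length
\cite{LS,KN}. Formal counting of strings gives the correct dimensions
\cite{KKR,KN}, and the Bethe ansatz is complete in its Wronskian form
\cite{MTV,RTV}, but neither fact locates the roots.

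In this paper we prove the hypothesis at fixed $q$ and finite density. The
quantity which controls it turns out to be the least vacancy number. For $q>1$ we
attach an exact eigenstate to each regular solution of the Bethe--Takahashi
equations and count these solutions. The count is the one found by Kuniba and
Nakanishi \cite{KN} in the crystal limit. For the isotropic chain we prove a
statement on the limit distribution of the roots. We do not treat $|q|=1$,
$q\ne1$, or the isotropic chain at zero magnetization, and for $N>2$ we obtain
almost all states rather than all of them.

The main tool for $q>1$ is identity \eqref{pos}. Its continuum form is familiar
from \cite{T,G}. Applied to a single finite configuration, it shows that
monotonicity of the counting functions improves itself. The main obstacle is that
strings of different types may collide. We remove it by letting the twist vary
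locally. For $q=1$ we use the fused transfer matrices, whose relation to holes is
known as string-charge duality \cite{IQNB}. That duality is usually derived from
the hypothesis, and we argue in the opposite direction.

Section~\ref{s2} contains the definitions and Theorems~\ref{th1}--\ref{th3}.
Section~\ref{s3} relates the Bethe equations to the spectrum and solves the
equations for the centres. The three theorems are proved in
Sections~\ref{s4}, \ref{s5} and~\ref{s6}.

\section{Basic structures}\label{s2}

\subsection{Transfer matrix and Bethe equations}

Let $q=e^\eta>1$ and
\begin{multline*}
R(u,v)=\sum_a E_{aa}\otimes E_{aa}+\frac{u-v}{qu-q^{-1}v}\sum_{a\ne b}E_{aa}\otimes E_{bb}\\
+\frac{q-q^{-1}}{qu-q^{-1}v}\sum_{a<b}(uE_{ab}\otimes E_{ba}+vE_{ba}\otimes E_{ab}).
\end{multline*}
Fix a twist $\kappa=\mathrm{diag}(\kappa_1,\dots,\kappa_N)$ with $|\kappa_a|=1$.
The periodic case $\kappa=1$ is allowed. The transfer matrix
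$\cT(t)=\mathrm{tr}_0\bigl(\kappa R_{0L}(t,1)\cdots R_{01}(t,1)\bigr)$ preserves the
weight spaces $\cH_\lambda\subset(\CC^N)^{\otimes L}$, which have dimension
$L!/\prod_a\lambda_a!$. For $N=2$ this is the XXZ chain with anisotropy $\cosh\eta$.

Put $n_a=\lambda_{a+1}+\dots+\lambda_N$, $t=e^{-\ii x}$ and
$f^{[k]}(x)=f(x+\ii k\eta)$. The variable $x$ is taken modulo $2\pi$. We write the
Bethe parameters of colour $a=1,\dots,N-1$ as $t^a_j=q^{-a}e^{-\ii x^a_j}$ and set
\[
Q_a(x)=\prod_{j=1}^{n_a}\sin\frac{x-x^a_j}2,\qquad Q_0(x)=\sin^L\frac x2,\qquad Q_N=1 .
\]
The Bethe equations and the eigenvalue of \cite[Theorem 1]{FKPR} become
\begin{gather}
y_a(x^a_j)=-1,\qquad
y_a=\frac{\kappa_{a+1}\,Q_{a-1}^{[-1]}Q_a^{[2]}Q_{a+1}^{[-1]}}
{\kappa_a\,Q_{a-1}^{[1]}Q_a^{[-2]}Q_{a+1}^{[1]}},\label{BE}\\
\Lambda=\frac{Q_0}{Q_0^{[2]}}\sum_{a=1}^N\Lambda_a,\qquad
\Lambda_a=\kappa_a\frac{Q_{a-1}^{[a+1]}Q_a^{[a-2]}}{Q_{a-1}^{[a-1]}Q_a^{[a]}}.\label{ev}
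\end{gather}

\subsection{Admissible solutions}

A \emph{type} is a pair $\al=(a,m)$ with $1\le a<N$ and $m\ge1$. Define
\begin{equation}\label{yam}
r_{a,m}=\frac{Q_a^{[-m]}}{Q_a^{[m]}},\qquad
y_{a,m}=\prod_{l=1}^m y_a^{[m+1-2l]}
=\Bigl(\frac{\kappa_{a+1}}{\kappa_a}\Bigr)^m\frac{r_{a-1,m}\,r_{a+1,m}}{r_{a,m-1}\,r_{a,m+1}} .
\end{equation}
The eigenvalues of the fused transfer matrices are sums over the semistandard
tableaux $\tau$ with $a$ rows, $m$ columns and entries at most $N$ \cite{BR,KNS}.
We normalize them by
\[
\sum_\tau\prod_{j,k}\Lambda_{\tau(j,k)}^{[a-m+2k-2j]}
=(\kappa_1\cdots\kappa_a)^m\,\frac{Q_0^{[a+m]}}{Q_0^{[a-m]}}\;T_{a,m}.
\]
Let $l_{jb}$ be the number of entries greater than $b$ in row $j$ of $\tau$. Since
$\Lambda_{b+1}/\Lambda_b=y_b^{[b]}$,
\begin{equation}\label{Tam}
T_{a,m}=r_{a,m}\sum_\tau\prod_{j=1}^a\prod_{b=j}^{N-1}
y_{b,l_{jb}}^{[1+(b-j)+(a-j)+(m-l_{jb})]},\qquad y_{b,0}=1.
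\end{equation}

When roots collide, equations \eqref{BE} need the usual regularity condition.

\begin{definition}
A collection $Q=(Q_a)$ is an \emph{admissible solution} if each $Q_a$ divides the
sum of the numerator and the denominator of $y_a$ in \eqref{BE}, and all the
functions $Q_0^{[a+m]}T_{a,m}$ are free of poles.
\end{definition}

\subsection{Strings and the main theorems}

A \emph{string} $s$ of type $(a,m)$ with centre $\xi_s$ consists of the roots
$\xi_s+\ii\eta(m+1-2l)$, $l=1,\dots,m$, of colour $a$. A \emph{pattern} $M$ of
weight $\lambda$ prescribes the number $M_\al$ of strings of each type, with
$\sum_m mM_{a,m}=n_a$. For $\al=(a,m)$ and $\be=(b,n)$ put
\[
K_{\al\be}=(2\delta_{ab}-\delta_{|a-b|,1})\min(m,n),\qquad
P_\al=L\delta_{a1}-\sum_\be K_{\al\be}M_\be,\qquad P=\min_\al P_\al .
\]
The $P_\al$ are the vacancy numbers, and the minimum is over all types.
Following \cite{KN}, set
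\begin{equation}\label{Om}
\Omega(M)=\det\bigl(P_\al\delta_{\al\be}+K_{\al\be}M_\be\bigr)
\prod_\al\frac1{M_\al}\binom{P_\al+M_\al-1}{M_\al-1},
\end{equation}
where the indices run over the types with $M_\al>0$.

A superscript $\xi$ will indicate that a function is built from exact strings with
centres $\xi=(\xi_s)$. For real centres $y^\xi_\al(x)=e^{\ii Z_\al(x)}$, where the
\emph{counting function} $Z_\al$ is real on $\RR$. The Bethe--Takahashi equations are
\begin{equation}\label{BT}
y^\xi_\al(\xi_s)=-1\qquad\text{for every string $s$, where $\al$ is the type of $s$.}
\end{equation}
A solution is \emph{regular} if the centres are real, those of the same type are
distinct, and $Z_\al'>0$ on $\RR$ for all types $\al$. Strings of the same type are
not ordered.

\begin{theorem}\label{th1}
There are constants $c,C>0$, depending only on $N$ and $q$, such that the
following holds for $L\ge2$ and for all patterns with $P\ge C\log L$.
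\begin{itemize}
\item[\rm(i)] Equations \eqref{BT} have exactly $\Omega(M)$ regular solutions.
\item[\rm(ii)] For each of them there is exactly one admissible solution whose
roots can be matched with the points of the strings with errors at most $e^{-cP}$.
\item[\rm(iii)] The admissible solutions obtained from all such patterns of weight
$\lambda$ are pairwise different. The product of $z-\Lambda(x)$ over them divides
the characteristic polynomial $\det\bigl(z-\cT(e^{-\ii x})\bigr)$ on $\cH_\lambda$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th2}
\begin{itemize}
\item[\rm(i)] Let $N=2$ and $L-2n_1\ge C\log L$. Then the solutions of
Theorem~\ref{th1} give all eigenvalues on $\cH_\lambda$, with their multiplicities.
Every eigenvalue has a unique set of $n_1$ Bethe roots, and this set is a union of
strings with real centres up to errors $e^{-c(L-2n_1)}$.
\item[\rm(ii)] Let $N$ be arbitrary, $L\to\infty$ and $\lambda/L\to z$, where
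$z_1>\dots>z_N>0$. For some $c'>0$ the number of solutions of Theorem~\ref{th1}
with $P\ge c'L$ is $(1-o(1))\dim\cH_\lambda$.
\end{itemize}
\end{theorem}

Together with spin reversal, part (i) covers all of the $2^L$ states except a
fraction $O(L^{-1/2}\log L)$.

Now consider the periodic isotropic chain of spins $1/2$. Each eigenvalue $t_1(x)$
of its transfer matrix on the states of total spin $L/2-n$ has a real Baxter
polynomial $Q$ of degree $n$, unique up to a factor \cite{MTV}:
\begin{equation}\label{TQ}
t_1(x)Q(x)=(x+\ii)^LQ(x-2\ii)+(x-\ii)^LQ(x+2\ii).
\end{equation}
Let $a_k(x)=k/\pi(x^2+k^2)$ for $k\ge1$, and let $a_0$ be the delta function.

\begin{theorem}\label{th3}
Take any sequence of eigenstates with $L\to\infty$ and $\limsup n/L<1/2$. Let $\nu$
be a vague limit point of the measures $L^{-1}\sum_{Q(x)=0}\delta_x$ on $\CC$. Then
there are nonnegative measures $\rho_m$ on $\RR$ such that $\nu$ is the sum of
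their translates by $\ii(m+1-2l)$, $1\le l\le m$. Moreover, all the hole densities
\begin{equation}\label{holes}
\sigma_m=a_m-\sum_{k\ge1}\sum_{l=1}^{\min(m,k)}(a_{m+k+2-2l}+a_{m+k-2l})*\rho_k
\end{equation}
are nonnegative.
\end{theorem}

Thus all but $o(L)$ of the roots in a bounded region belong to strings with
deviations $o(1)$. No assumption is made on how the eigenstates are chosen.

\section{Preliminary results}\label{s3}

Up to the end of Section~\ref{s4}, the positive constants $c,C$ and those implied
by $O(\cdot)$ depend only on $N$ and $q$, and they may change from line to line. We
may assume that $P$ and $L$ are large. There are at most $NL$ strings.

\subsection{Relation between admissible solutions and the spectrum}

In this subsection the $\kappa_a$ are any nonzero numbers and $Q_0$ is any product
of $L$ sines, which corresponds to an inhomogeneous chain. Call a solution of
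\eqref{BE} \emph{separated} if the roots of each colour are simple, no two of them
differ by $2\ii\eta$, and for $0\le a<b$ no zero of $Q_a$ is congruent to a zero of
$Q_b$ modulo $\ii\eta\ZZ$.

\begin{lemma}\label{sep}
A separated solution is admissible.
\end{lemma}
\begin{proof}
In the sum over columns ($m=1$), the function $Q_b$ occurs only in the terms which
contain exactly one of the entries $b$, $b+1$. These terms come in pairs, whose
residues at the zeros of $Q_b$ cancel by \eqref{BE}. By the Jacobi--Trudi formula
\cite{BR,KNS}, every tableau sum is a polynomial in shifted column sums. So poles
can occur only at shifts of the zeros of $Q_0$. By \eqref{yam} and \eqref{Tam}, the
only denominator of $T_{a,m}$ which vanishes there is $Q_0^{[a+m]}$.
\end{proof}

The next statement is a form of the Wronskian description of the spectrum \cite{RTV}.

\begin{proposition}\label{spec}
Let $\kappa_a/\kappa_b\notin q^{\ZZ}$ for $a\ne b$. The product of $z-\Lambda(x)$ over
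all admissible solutions divides $\det(z-\cT(e^{-\ii x}))$ on $\cH_\lambda$.
\end{proposition}
\begin{proof}
Choose $\omega_a$ with $e^{2\ii\eta\omega_a}=\kappa_a$ and consider functions
$f_a=e^{\omega_ax}t^{\lambda_a/2}\varphi_a(1/t)$ with $\varphi_a(0)=1$. Write
$\mathrm{Cas}(g_1,\dots,g_k)=\det(g_i^{[k+1-2j]})$ and consider the relations
\begin{equation}\label{cas}
\mathrm{Cas}(f_{a+1},\dots,f_N)=\mathrm{const}\cdot e^{(\omega_{a+1}+\dots+\omega_N)x}Q_a,
\qquad 0\le a<N.
\end{equation}
For polynomials $\varphi_a$ of degrees at most $\lambda_a$, the relation with $a=0$
defines a weighted homogeneous map $\CC^L\to\CC^L$, $\varphi\mapsto Q_0$. By the
condition on $\kappa$, degrees add under this map, so only the origin goes to the
origin. Hence the map is finite, of degree $L!/\prod\lambda_a!=\dim\cH_\lambda$.

We show that an admissible solution comes from a point of the fibre over $Q_0$. Let
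$\partial f=f^{[2]}$. The equation
\[
(1-\Lambda_1\partial^{-1})\cdots(1-\Lambda_N\partial^{-1})f^{[N+1]}=0
\]
has nonresonant exponents $\kappa_aq^{\lambda_a}$ at $t=\infty$. It therefore has
solutions $f_a$ of the above form with meromorphic $\varphi_a$, and they satisfy
\eqref{cas}. For the vector $f=(f_a)$, the determinant formula for tableau sums
\cite{KLWZ,KNS} gives
\[
\det\bigl(f^{[-m]},f^{[m+2]},f^{[m+4]},\dots,f^{[m+2N-2]}\bigr)
=\mathrm{const}\cdot e^{(\omega_1+\dots+\omega_N)x}\,Q_0^{[N-1+m]}T_{N-1,m}.
\]
Thus the pairing of $f$ with $f^{[2m+2]}\wedge\dots\wedge f^{[2m+2N-2]}$ is entire.
Near a given point, $N$ consecutive covectors of this kind with large $m$ are
holomorphic. They are independent, because their determinant is a product of
shifted Casoratians. So $f$ is entire. The difference equation bounds $\varphi_a$
by a power of $|1/t|$, and the exponents $\kappa_aq^{-\lambda_a}$ at $t=0$ show that
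$\varphi_a$ is a polynomial of degree $\lambda_a$.

It remains to see that $\det(z-\cT)$ is the product of $z-\Lambda$ over the fibre,
with multiplicities. Both sides are analytic in $\kappa$ and in the inhomogeneities
$t^0_j$, so we may take generic $t^0_j$ and small $\kappa_a/\kappa_{a+1}$. There are
$\dim\cH_\lambda$ points with $\{t^0_j\}\supset\{t^1_j\}\supset\dots\supset\{t^{N-1}_j\}$.
Near such a point \eqref{BE} reads
\[
\prod_k(t^a_j-t^{a-1}_k)=\frac{\kappa_a}{\kappa_{a+1}}\,U^a_j\prod_k(t^a_j-t^{a+1}_k)
\]
with $U^a_j$ regular and nonzero. The implicit function theorem gives a solution.
Along each chain of nearby parameters the successive differences are nonzero and of
increasing orders of magnitude, so the solution is separated. The values of the
weight function, with denominators cleared, at the nested points form a triangular
matrix with nonzero diagonal (see \cite{RTV}, and \cite{KPT} for the
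identification of the weight functions). By \cite[Theorem 1]{FKPR} we obtain a basis
of eigenvectors. The corresponding solutions exhaust the fibre.
\end{proof}

\subsection{Positivity of the counting functions}

We write $f=\sum_j\hat f(j)e^{\ii jx}$, call $\hat f(0)$ the mean of $f$, and take
convolutions and $L^2$ norms with respect to $dx/2\pi$. Define $\vartheta_k$ by
\[
\frac{\sin\frac12(x-\ii k\eta)}{\sin\frac12(x+\ii k\eta)}=-e^{\ii\vartheta_k(x)},
\qquad\text{so that}\quad \widehat{\vartheta_k'}(j)=e^{-k\eta|j|}.
\]
A string of type $(a,n)$ contributes to $r_{a,m}$ the factors
$-e^{\ii\vartheta_k(x-\xi_s)}$ with $k=m+n+1-2l$, $1\le l\le\min(m,n)$. We regard
$Q_0$ as $L$ strings of type $(0,1)$ with centre $0$. Hence $Z_\al$ is a constant
plus at most $4L$ terms $\pm\vartheta_k(x-\xi_s)$ with $k\ge1$.

Let $\rho_\al=2\pi\sum\delta_{\xi_s}$, the sum being over the strings of type $\al$,
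and put
\[
A_{mn}(j)=\sum_{l=1}^{\min(m,n)}e^{-(m+n+1-2l)\eta|j|},\qquad
K_{\al\be}(j)=(2\cosh(\eta j)\,\delta_{ab}-\delta_{|a-b|,1})A_{mn}(j).
\]
Then $K(0)=K$ and
\begin{equation}\label{Ainv}
2\cosh(\eta j)A_{mn}-A_{m-1,n}-A_{m+1,n}=\delta_{mn}.
\end{equation}
From \eqref{yam} and \eqref{Ainv} we get
\begin{equation}\label{Zhat}
\widehat{Z'_\al}(j)=L\delta_{a1}e^{-m\eta|j|}-\sum_\be(K_{\al\be}(j)-\delta_{\al\be})\hat\rho_\be(j).
\end{equation}
In particular, $Z_\al'$ has mean $P_\al+M_\al$. Put $\sigma_\al=Z'_\al-\rho_\al$,
$\sigma_{a,0}=0$ and $\rho_{N,m}=0$. Applying \eqref{Ainv} to \eqref{Zhat}, we obtain
for arbitrary real centres
\begin{equation}\label{pos}
Z'_{a,m}=\chi*(\sigma_{a,m-1}+\sigma_{a,m+1}+\rho_{a-1,m}+\rho_{a+1,m}),
\end{equation}
where
\[
\chi(x)=\sum_j\frac{e^{\ii jx}}{2\cosh\eta j}
=\frac\pi{2\eta}\sum_{n\in\ZZ}\operatorname{sech}\frac{\pi(x+2\pi n)}{2\eta}.
\]
Note that $\Re\chi>0$ in the strip $|\Im x|<\eta$.

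\begin{lemma}\label{count}
Let $\xi$ be a regular solution and $P\ge C$. Then on the real line
\begin{equation}\label{Zb}
c(P_\al+M_\al)\le Z'_\al\le C(P_\al+M_\al),\qquad |Z''_\al|\le C(P_\al+M_\al),
\end{equation}
and these bounds remain uniform as $\eta$ increases to $\infty$. Centres of the same
type are at distance at least $c/L$. For some $c_0>0$,
\begin{equation}\label{small0}
|y^\xi_a(x+\ii k\eta+\ii L^{-2})|\le L^Ce^{-c_0P},\qquad x\in\RR,\quad k=1,2,\dots
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{BT}, the intervals $I_s=\{x:|Z_\al(x)-Z_\al(\xi_s)|<\pi\}$ of the strings of
type $\al$ are disjoint. Let $g_\al=Z_\al-Z_\al(\xi_s)-\pi\operatorname{sgn}(x-\xi_s)$ on
$I_s$, and $g_\al=0$ elsewhere. Then $|g_\al|\le\pi$, and $\sigma_\al-g_\al'$ is the
restriction of $Z'_\al$ to the complement of the intervals. So \eqref{pos} takes
the form
\[
Z'_\al=\chi*\mu+(\chi*g)',\qquad \mu\ge0,\quad |g|\le2\pi,
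\]
where $\mu$ has mean $2(P_\al+M_\al)$. On $\RR$ the kernel $\chi$ is bounded below, and
it is bounded together with its derivatives. This gives \eqref{Zb}. The spacing of
the centres follows because $P_\al+M_\al\le2L$.

For $0\le\tau<\eta$ we have
\[
-\log|y^\xi_\al(x+\ii\tau)|=\int_0^\tau\Re(\chi*\mu)(x+\ii\tau')\,d\tau'+\Im(\chi*g)(x+\ii\tau).
\]
The integral is nonnegative, and it is at least $c_0P$ when $\tau\ge\eta/2$. The last
term is $O\bigl(\log\frac{2\eta}{\eta-\tau}\bigr)$, since $\chi$ has a simple pole at
$\ii\eta$. Finally $y_a^{[k]}=y_{a,k+1}/y_{a,k}^{[-1]}$ and
$|y_\al^\xi(\bar x)|=|y^\xi_\al(x)|^{-1}$, so
\[
|y^\xi_a(x+\ii k\eta+\ii\tau)|=|y^\xi_{a,k+1}(x+\ii\tau)|\;|y^\xi_{a,k}(x+\ii\eta-\ii\tau)| .
\]
Take $\tau=L^{-2}$.
\end{proof}

\subsection{Solution of the Bethe--Takahashi equations}

For a string $s$ of type $\al$ put $\cZ_s(\xi)=Z_\al(\xi_s)$, and let
$\cG=(\partial\cZ_s/\partial\xi_{s'})$ be the Gaudin matrix.

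\begin{lemma}\label{gaudin}
At a regular solution with $P\ge C$ the matrix $\cG$ is symmetric and $\cG\ge1$,
uniformly as $\eta$ increases.
\end{lemma}
\begin{proof}
For a real vector $v$ put $V_\al=2\pi\sum v_s\delta_{\xi_s}$ and
$W_\al=\sum v_sZ'_\al\mathbf 1_{I_s}$, with sums over the strings of type $\al$. By
\eqref{Zhat}, $\cG$ is symmetric and
\[
(v,\cG v)=\sum_sZ'_\al(\xi_s)v_s^2+\sum_j\bigl(\hat V(j),(K(j)-1)\hat V(j)\bigr).
\]
By \eqref{Zb} the first sum is $(1+O(1/P))\|W\|^2$. The difference $W_\al-V_\al$ is the
derivative of $\sum v_sg_\al\mathbf 1_{I_s}$, whose modulus is at most $C|W_\al|/P$.
Hence $\|\hat W(j)-\hat V(j)\|\le C|j|\,\|W\|/P$, which vanishes for $j=0$.

For $j\ne0$, \eqref{Ainv} shows that
$K(j)=(2\cosh\eta j-J')\otimes(2\cosh\eta j-J)^{-1}$, where $J$ and $J'$ are symmetric
of norm at most $2$. Thus $\|K(j)-1\|\le Ce^{-\eta|j|}$ and $K(j)\ge c$. Also
$K(0)\ge c$, because the matrix $(\min(m,n))$ is at least $1/4$. Therefore
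\[
(v,\cG v)=\sum_j\bigl(\hat W(j),K(j)\hat W(j)\bigr)+O(1/P)\|W\|^2\ge c\|W\|^2\ge cP\sum_s v_s^2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{BTcount}
If $P\ge C$, equations \eqref{BT} have exactly $\Omega(M)$ regular solutions. Locally
they depend continuously on $\kappa$.
\end{proposition}
\begin{proof}
The equations are smooth in $e^{-\eta}\in[0,q^{-1}]$ and in $\kappa$. By
Lemma~\ref{count}, regularity is both an open and a closed condition on solutions.
By Lemma~\ref{gaudin}, the regular solutions form a finite covering of the space of
parameters. So we may count them at $e^{-\eta}=0$, where
\[
Z_\al(x)=\mathrm{const}+(P_\al+M_\al)x+\sum_\be(K_{\al\be}-\delta_{\al\be})\sum_{s\text{ of type }\be}\xi_s .
\]
This is the case studied in \cite{KN}. Mark one string of each type that occurs. The
other centres of type $\al$ differ from the marked one by distinct nonzero multiples
of $2\pi/(P_\al+M_\al)$, which gives the binomial coefficients in \eqref{Om}. The marked
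centres satisfy a linear system on a torus with matrix
$(P_\al\delta_{\al\be}+K_{\al\be}M_\be)$. Its determinant is positive and equals the
number of solutions. Forgetting the marks divides the count by $\prod M_\al$.
\end{proof}

\section{Deformation of the strings}\label{s4}

\subsection{Local twists}

Fix a regular solution $\xi^*$ and a number $\ve$ with
\begin{equation}\label{eps}
e^{-c_0P/8}\le\ve\le L^{-C_1}.
\end{equation}
Here $C_1$ is large compared with the exponents $C$ below, which do not depend on it.
Vectors carry the maximum norm. On the polydisc $|\xi-\xi^*|\le L^{-4}$ the matrix
$\cG$ changes by $O(L^{-3})$ in the associated operator norm, while
$\|\cG(\xi^*)^{-1}\|\le\sqrt{NL}$. So on this polydisc
\begin{equation}\label{inj}
|\xi-\xi'|\le CL\,|\cZ(\xi)-\cZ(\xi')| .
\end{equation}
We let $\xi$ vary in the domain
\[
\cP=\{\xi:\ |\Re\xi_s-\xi_s^*|<L^{-4}/4,\ |\Im\xi_s|<\ve/2\ \text{ for all }s\}.
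\]
Let $D$ be the union of the discs $|x-\xi^*_s|<L^{-4}$, and let $D'\subset D$ be the
union of the discs $|x-\Re\xi_s|<\ve$. The components of both sets are simply
connected. By Lemma~\ref{count}, each contains at most one centre of each type.

We now change the equations so that $\xi$ solves \eqref{BT}. Fix a colour $a$ and a
component $D_0$ of $D$. Put $\gamma_m=\cZ_s(\xi^*)-\cZ_s(\xi)$ if $D_0$ contains the centre
of a string $s$ of type $(a,m)$, and $\gamma_m=0$ otherwise. Then $\sum_m|\gamma_m|\le1$.
Multiply $y_a$ on $D_0+\ii\eta(m-1)$ by $e^{\ii(\gamma_m-\gamma_{m-2})}$ for every $m\ge1$.
This multiplies $y_{a,m}$ on $D_0$ by $e^{\ii\gamma_m}$.

For the rest of this section $y_a$, $y_\al$ and $T_\al$ denote the modified functions
on $D+\ii\eta\ZZ$, and admissibility refers to them. For centres $\zeta$ close to $\xi$,
\begin{equation}\label{twBT}
y^\zeta_\al(\zeta_s)=-e^{\ii(\cZ_s(\zeta)-\cZ_s(\xi))}.
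\end{equation}
For $\xi=\xi^*$ nothing has been changed. The modification can be produced by
multiplying the $Q_a$ by nonzero locally constant functions, so Lemma~\ref{sep}
remains valid.

If all roots lie in $D+\ii\eta\ZZ$, write $Q_a(x)=\prod_kp_{a,k}(x-\ii k\eta)$, where
$p_{a,k}$ is a product of sines with zeros in $D$. We say that $Q$ is \emph{near} $\xi$
if each $p_{a,k}$ has as many factors as $p^\xi_{a,k}$ and
\begin{equation}\label{near}
\sup_{x\notin D'}|p_{a,k}/p^\xi_{a,k}-1|<\ve .
\end{equation}
Then the two functions have equally many zeros in each component of $D'$, and
$p_{a,k}=1$ for $|k|\ge L$.

\begin{lemma}\label{dom}
Let $Q$ be near $\xi$, and let $\al=(a,m)$ with $m\le L$. On $D\setminus D'$ we have
$y_\al=O(1)$ and
\begin{equation}\label{three}
T_\al=r_\al(1+E^0_\al),\quad T^{[1]}_\al=r^{[1]}_\al(1+E^+_\al),\quad
T^{[-1]}_\al=r^{[-1]}_\al(1+y_\al+E^-_\al),
\end{equation}
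where each $E$ is $O(L^C\ve^5)$. If $\tilde Q$ is also near $\xi$ and
\[
\mathsf d=\max_{b,k}\sup_{x\notin D'}|\log(p_{b,k}/\tilde p_{b,k})|,
\]
then $E-\tilde E=O(L^C\ve^5\mathsf d)$.
\end{lemma}
\begin{proof}
Let $x\in D\setminus D'$ and $k\ge1$. Compare $y^\xi_a(x+\ii k\eta)$ with the unmodified
value $y_a^{\xi^*}(\Re x+\ii k\eta+\ii L^{-2})$. After the cancellations inside each
string, both are ratios of $O(L)$ sines. Each sine of the numerator grows by a factor
at most $1+O(L^{-2})$. Sines of the denominator can be small only for the types
$(a,k\pm1)$. At most two of these have their centre within $c/L$ of $x$, and each of
them costs a factor $O(1/\ve)$. The others change by factors $1+O(1/L)$. Passing from
$Q^\xi$ to $Q$ costs a factor $1+O(L\ve)$. By \eqref{small0} and \eqref{eps},
$|y_a^{[k]}|\le L^C\ve^6\le\ve^5$.

Next, $y_{b,l}=O(1)$, since $Z'_{b,l}=O(L)$ near the real line. For $k,l\ge1$ the
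function $y_{b,l}^{[k]}$ is the product of $y_{b,\max(l-k,0)}$ and $\min(k,l)$ factors
$y_b^{[k']}$ with $k'\ge1$. Hence
\begin{equation}\label{small}
y^{[k]}_{b,l}=O(\ve^5)\quad\text{on }D\setminus D',\qquad k,l\ge1 .
\end{equation}

The sum \eqref{Tam} has at most $(m+1)^{N^2}$ terms, each with at most $N^2$ factors.
One term is $1$ and one is $y_\al^{[1]}$. All shifts are at least $1$, and every other
term contains a nontrivial factor with shift at least $2$. This proves
\eqref{three}. Replacing $Q$ by $\tilde Q$ multiplies each term by $e^{O(L\mathsf d)}$.
\end{proof}

\subsection{An a priori estimate}

\begin{proposition}\label{apriori}
For each $\xi\in\cP$ there is at most one admissible solution near $\xi$. For this
solution the left hand side of \eqref{near} is $O(L^C\ve^4)$.
\end{proposition}
\begin{proof}
Let $f$ be holomorphic and bounded on $D\setminus D'$. Denote by $\Pi f$ its singular
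part: the periodic function which is holomorphic outside $\overline{D'}$, has opposite
finite limits at $\pm\ii\infty$, and is such that $f-\Pi f$ extends holomorphically to $D$.
It is the Cauchy integral over $\partial D'$ with kernel $\frac12\cot\frac{x-w}2$. On
$\partial D$ this integral is at most $CL^5\ve\sup|f|\le\sup|f|$. The maximum principle
then gives $|\Pi f|\le3\sup|f|$ outside $D'$. If $f$ is the principal logarithm of a
ratio such as \eqref{near}, then $\Pi f=f$.

Let $Q$ be admissible and near $\xi$. Fix $\al=(a,m)$ and write $p_k=p_{a,k}$. Let
$\pi^\xi_\al=\prod\sin\frac12(x-\xi_s)$, the product being over the strings of type $\al$.
Then
\[
p^\xi_{-m}=p^\xi_m,\qquad p^\xi_{m-1}=\pi_\al^\xi\,p^\xi_{m+1}.
\]
Up to factors which are holomorphic and nonzero on $D$, the functions $r_\al$,
$r_\al^{[1]}$, $r_\al^{[-1]}$ are
\[
p_{-m}/p_m,\qquad p_{1-m}/p_{m+1},\qquad p_{-m-1}/p_{m-1}.
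\]
By admissibility the three left hand sides in \eqref{three} are holomorphic in $D$.
We use them in turn.

1. The function $(1+E^0_\al)p_{-m}/p_m$ is holomorphic in $D$. It is close to $1$ on
$D\setminus D'$, and hence on $D$. Applying $\Pi$ to its logarithm gives
\begin{equation}\label{e1}
\log(p_m/p_{-m})=\Pi\log(1+E_\al^0).
\end{equation}

2. The function $(1+E^+_\al)p_{1-m}/p_{m+1}$ is holomorphic in $D$ and equals
$\pi^\xi_\al(1+O(\ve))$ on $D\setminus D'$. So it has one zero $\zeta_s$ in the component
of $D'$ containing each centre $\xi_s$ of type $\al$, and no other zeros. The
components have diameter $O(L\ve)$, so the maximum principle gives
$\zeta_s-\xi_s=O(L\ve^2)$. Dividing by $\pi_\al^\zeta$ and arguing as in step 1, we get
\begin{equation}\label{e2}
\log(\pi^\zeta_\al\,p_{m+1}/p_{1-m})=\Pi\log(1+E^+_\al).
\end{equation}
Descending from $m=L$, relations \eqref{e1} and \eqref{e2} yield, outside $D'$,
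\begin{equation}\label{ph}
p_{a,k}=p^\zeta_{a,k}\,e^{h_{a,k}},\qquad h_{a,k}=O(L^C\ve^5).
\end{equation}
Here $h_{a,k}$ is a sum of at most $2L$ terms $\pm\Pi\log(1+E)$. In particular
$y_\al=y_\al^\zeta e^{H}$, where $H$ is a signed sum of $O(L)$ shifted functions $h_{b,k}$.

3. By the third relation in \eqref{three}, the function
$e^{h_{a,-m-1}-h_{a,m-1}}(1+y_\al+E_\al^-)$ extends holomorphically to $D$ and is
divisible by $\pi^\zeta_\al$. Therefore
\[
\Psi=e^{h_{a,-m-1}-h_{a,m-1}}\bigl(1+y_\al^\zeta e^H+E_\al^-\bigr)-1-y^\zeta_\al
\]
is holomorphic in $D$, and by \eqref{twBT}
\begin{equation}\label{e3}
e^{\ii(\cZ_s(\zeta)-\cZ_s(\xi))}=1+\Psi(\zeta_s).
\end{equation}
On $D\setminus D'$, and hence on $D$, we have $\Psi=O(L^C\ve^5)$. The exponent in
\eqref{e3} is small by step 2, so \eqref{inj} gives $\zeta-\xi=O(L^C\ve^5)$. With
\eqref{ph} this proves the estimate.

Let $\tilde Q$ be a second solution. By Lemma~\ref{dom},
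$h-\tilde h=O(L^C\ve^5\mathsf d)$, and so on $D$
\[
\Psi-\tilde\Psi=O\bigl(L^C\ve^5(\mathsf d+|\zeta-\tilde\zeta|)\bigr).
\]
Cauchy's inequality gives $\Psi'=O(L^C\ve^5)$ on $D'$. Subtracting the two relations
\eqref{e3} and using \eqref{inj}, we find $\zeta-\tilde\zeta=O(L^C\ve^5\mathsf d)$. Then
\eqref{ph} gives $\mathsf d\le L^C\ve^4\mathsf d$, whence $\mathsf d=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

\begin{lemma}\label{generic}
Let $\xi\in\cP$, and suppose that all the centres and the point $0$ are at mutual
distances greater than $L^{-7}$. Then there is an admissible solution near $\xi$.
\end{lemma}
\begin{proof}
Look for roots $\xi_s+\ii\eta(m+1-2l)+e_{s,l}$. As unknowns take $e_s=e_{s,1}$ and
$d_{s,l}=e_{s,l}-e_{s,l+1}$. Multiply the Bethe equations of the top $l$ roots of the
string $s$. The factors which involve two of these roots cancel, and we obtain
\begin{equation}\label{fix}
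\sin\tfrac12d_{s,l}=B_{s,l}(e,d)\quad(l<m),\qquad B_{s,m}(e,d)=1 .
\end{equation}
Each $B_{s,l}$ is a constant times a ratio of $O(L^2)$ sines. For $|e_{s,l}|\le\ve$ their
arguments stay at distance at least $cL^{-7}$ from $\pi\ZZ$. So $B_{s,l}\ne0$, and the
first and second derivatives of $\log B_{s,l}$ are $O(L^C)$.

For $l<m$ the residue of $(y^\xi_{a,l})^{[m-l]}$ at $\xi_s$ equals $-2B_{s,l}(0,0)$.
Integrating \eqref{small} over the circle $|x-\Re\xi_s|=\ve$ gives $B_{s,l}=O(\ve^6)$. For
$l=m$, relation \eqref{twBT} gives $B_{s,m}(e,0)=e^{\ii(\cZ_s(\xi+e)-\cZ_s(\xi))}$. Thus
the vector $b=(-\ii\log B_{s,m})_s$ satisfies
\[
b=\cG(\xi)e+O\bigl(L^C(|d|+|e|^2)\bigr).
\]
The map $(e,d)\mapsto\bigl(e-\cG(\xi)^{-1}b,\ (2\arcsin B_{s,l})_{l<m}\bigr)$ therefore
sends the polydisc $|e|\le\ve^4$, $|d|\le\ve^5$ into itself. By Brouwer's theorem
\eqref{fix} has a solution there. All $d_{s,l}$ are nonzero, so we obtain a separated
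solution of the Bethe equations. It is near $\xi$, and it is admissible by
Lemma~\ref{sep}.
\end{proof}

\noindent{\it Proof of Theorem~\ref{th1}.} Part (i) is Proposition~\ref{BTcount}.

Take the elementary symmetric functions of the zeros of the $p_{a,k}$ as coordinates.
The pairs $(\xi,Q)$ with $Q$ near $\xi\in\cP$ form an open set. Admissibility is the
vanishing of contour integrals over translates of $\partial D$, and these depend
holomorphically on $(\xi,Q)$. So the admissible pairs form a closed analytic subset. By
Proposition~\ref{apriori} they satisfy \eqref{near} with $\ve/2$ on the right, and
hence their projection to $\cP$ is proper. By Remmert's theorem, the image of an
analytic set under a proper holomorphic map is analytic. By Lemma~\ref{generic} our
image contains a nonempty open set. It is therefore all of $\cP$, and it contains $\xi^*$.

Choose $\ve=e^{-c_0P/8}$. If $P\ge C\log L$, both $\ve$ and $\ve^{1/4}$ satisfy
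\eqref{eps}. We have found an admissible solution of the original equations with errors
at most $2NL\ve\le\ve^{3/4}$. Any solution with errors at most $\ve^{3/4}$ is near $\xi^*$
for the parameter $\ve^{1/4}$, so it is unique. This proves (ii).

Suppose that two regular solutions $\xi$, $\xi'$ give the same $Q$. The numbers of zeros
of the $p_{a,k}$ determine the pattern. The argument principle applied to
$p_{a,m-1}/p_{a,m+1}$ shows that $\xi-\xi'=O(L\ve)$ after relabelling. Then the entries of
$\cZ(\xi)-\cZ(\xi')$ are small multiples of $2\pi$, so they vanish, and $\xi=\xi'$ by
\eqref{inj}. For distinct $\kappa_a$, part (iii) now follows from
Proposition~\ref{spec}. Admissibility is preserved under limits, so the uniqueness in
(ii) makes the solutions continuous in $\kappa$. The divisibility passes to the limit
for every twist.\hfill$\square$

\section{Counting of the string states}\label{s5}

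\subsection{Proof of Theorem~\ref{th2} for $N=2$}

Here every pattern satisfies $P\ge L-2n_1$, so Theorem~\ref{th1} applies to all of them.
Kuniba and Nakanishi \cite{KN} proved that the sum of $\Omega(M)$ over the patterns with
$\sum_m mM_{1,m}=n_1$ is $\binom L{n_1}$. So the two polynomials in
Theorem~\ref{th1}(iii) coincide.

Suppose that $Q_1$ and $\tilde Q_1$, both with $n_1$ roots, give the same $\Lambda$. By
\eqref{ev}, the modulus of $\mathrm{Cas}(Q_1,\tilde Q_1)/Q_0$ is invariant under the shift
by $2\ii\eta$. It tends to zero at $\ii\infty$ because $2n_1<L$. Hence the Casoratian
vanishes and the roots coincide.\hfill$\square$

\subsection{General case}

For $N>2$ some patterns have small or negative vacancy numbers, so we use a different
argument. Put $w(M)=\prod_\al\binom{P_\al+M_\al}{M_\al}$. By \cite{KKR}, the sum of $w(M)$
over the patterns of weight $\lambda$ with $P\ge0$ is the number $f^\lambda$ of standard
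tableaux of shape $\lambda$. The hook length formula gives
\begin{equation}\label{hook}
f^\lambda/\dim\cH_\lambda\to\prod_{a<b}(1-z_b/z_a).
\end{equation}
For a diagonal matrix $\theta=(\theta_\al)$ let $\cD(\theta)=\det(1+\theta(K-1))$. We have
$|K_{\al\be}-\delta_{\al\be}|\le2m$. By Hadamard's inequality, the expansion in principal
minors converges and is continuous in the norm $\sum m|\theta_{a,m}|$. From \eqref{Om},
\begin{equation}\label{ratio}
\Omega(M)=w(M)\,\cD(\theta^M),\qquad \theta^M_\al=M_\al/(P_\al+M_\al),\qquad\text{if }P>0.
\end{equation}

As in \cite{KLO}, the typical pattern is described by the Schur functions
$S_{a,m}=s_{(m^a)}(z)$. They satisfy $S_{a,m}^2=S_{a,m-1}S_{a,m+1}+S_{a-1,m}S_{a+1,m}$. By
Weyl's formula, $\mathsf S_{a,m}=S_{a,m}/(z_1\cdots z_a)^m$ tends to a positive limit as
$m\to\infty$, and the convergence is uniform on a complex neighbourhood of $z$. Put
\[
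\theta_{a,m}(z)=1-\frac{\mathsf S_{a,m-1}\mathsf S_{a,m+1}}{\mathsf S_{a,m}^2}
=\Bigl(\frac{z_{a+1}}{z_a}\Bigr)^m\frac{\mathsf S_{a-1,m}\mathsf S_{a+1,m}}{\mathsf S_{a,m}^2}.
\]
These numbers lie in $(0,1)$ and decay exponentially in $m$. Telescoping gives
$\prod_m(1-\theta_{a,m})^{\min(m,n)}=\mathsf S_{a,n}^{-1}$. So for every pattern of weight
$\lambda$
\begin{equation}\label{gen}
\prod_\al\theta_\al^{M_\al}(1-\theta_\al)^{P_\al}=\frac{z^\lambda}{(z_1+\dots+z_N)^L}.
\end{equation}

The next lemma is an analytic version of a Jacobian identity from \cite{KN}.

\begin{lemma}\label{jac}
We have $\cD(\theta(z))=\prod_{a<b}(1-z_b/z_a)^{-1}$.
\end{lemma}
\begin{proof}
Truncate to $m\le n$. The matrix $(\min(m,m'))$ has determinant $1$, and its inverse is
minus the second difference with boundary conditions $u_0=0$, $u_{n+1}=u_n$. So the
truncated determinant is that of the block tridiagonal operator
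\[
u\mapsto(1-\theta_{a,m})(2u_{a,m}-u_{a,m-1}-u_{a,m+1})+\theta_{a,m}(2u_{a,m}-u_{a-1,m}-u_{a+1,m}).
\]
Vary $z$ with $z_1\cdots z_N$ fixed. The differentials $u_{a,m}=d\log S_{a,m}$ annihilate
this expression and vanish at $m=0$, but they violate the condition at $n+1$.
Eliminating $u_{a,2},\dots,u_{a,n}$, we find that the determinant equals
\[
\prod_{a}\prod_{m\le n}(1-\theta_{a,m})\cdot
\det\frac{\partial\log(S_{a,n+1}/S_{a,n})}{\partial\log S_{b,1}} .
\]
As $n\to\infty$, the product tends to $\prod_a\mathsf S_{a,1}^{-1}$ and
$S_{a,n+1}/S_{a,n}\to z_1\cdots z_a$. The $S_{b,1}$ are the elementary symmetric functions,
whose Jacobian is the Vandermonde determinant. Hence
\[
\det\frac{\partial\log S_{b,1}}{\partial\log(z_1\cdots z_a)}
=\prod_a\mathsf S_{a,1}^{-1}\prod_{a<b}(1-z_b/z_a),
\]
and the lemma follows.
\end{proof}

\noindent{\it Proof of Theorem~\ref{th2}(ii).} Here $\sum z_a=1$. By \eqref{gen},
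$w(M)z^\lambda$ is a product of binomial probabilities with parameters $\theta_\al$ and
at most $2L$ trials each. Also $f^\lambda z^\lambda=e^{o(L)}$, and there are $e^{o(L)}$
patterns. By Hoeffding's inequality and a diagonal argument, there are sets
$\mathcal M_L$ of patterns with $P\ge0$ such that
$\sum_{\mathcal M_L}w(M)\sim f^\lambda$ and, for each fixed $\al$,
\[
M_\al=\theta_\al(P_\al+M_\al)+o(L)\quad\text{uniformly on }\mathcal M_L .
\]

Take any sequence $M\in\mathcal M_L$ and pass to a subsequence on which
$M_\al/L\to\bar M_\al$ for all $\al$. Since $\sum_{m>n}M_{a,m}\le L/n$, the ratios $P_\al/L$
converge to $\bar P_\al=\delta_{a1}-(K\bar M)_\al$, and
\begin{equation}\label{saddle}
\bar M_\al/\theta_\al=\bar P_\al/(1-\theta_\al).
\end{equation}
Identity \eqref{gen} holds, as an identity in $z$, for the real pattern $\bar M$ with
$L=1$ and with its own weight $\bar\lambda$. By \eqref{saddle} the logarithmic derivatives
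of the left hand side vanish at our point $z$. Those of the right hand side are
$\bar\lambda_a/z_a-1$, so $\bar\lambda=z$. Thus no mass escapes to infinitely long strings,
and $\sum m|M_{a,m}/L-\bar M_{a,m}|\to0$. In particular $P_\al/L\to\bar P_\al$ uniformly
in $\al$.

Taking means in \eqref{pos} gives $\bar P_{a,m+1}\le2(\bar P_{a,m}+\bar M_{a,m})$. If some
$\bar P_{a,m}$ vanished, then by \eqref{saddle} all later ones would vanish too. But
$\bar P_{a,m}\to z_a-z_{a+1}>0$. Hence $\inf_\al\bar P_\al>0$, and consequently
$\cD(\theta^M)\to\cD(\theta(z))$.

The sequence was arbitrary. So for large $L$ we have $P\ge c'L$ on $\mathcal M_L$, and the
convergence of $\cD$ is uniform there. By \eqref{ratio}, Lemma~\ref{jac} and \eqref{hook},
$\sum_{\mathcal M_L}\Omega(M)\sim\dim\cH_\lambda$. The opposite bound is contained in
Theorem~\ref{th1}(iii).\hfill$\square$

\section{The isotropic chain}\label{s6}

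\subsection{Preliminary relations}

In this section $f^{[k]}(x)=f(x+\ii k)$, and $\Sigma$ is the strip $|\Im x|<1$. Let $t_m(x)$
be the eigenvalue of $\mathrm{tr}\prod_j(x+2\ii\,\vec S\cdot\vec\sigma_j)$, where $\vec S$ is an
auxiliary spin $m/2$. Thus $t_0=x^L$, and $t_1$ is as in \eqref{TQ}. The fusion formula
\cite{KR,KNS} reads
\begin{equation}\label{fus}
G_m:=\frac{t_m}{Q^{[m+1]}Q^{[-m-1]}}=\sum_{l=0}^mF^{[m-2l]},\qquad F=\frac{t_0}{Q^{[1]}Q^{[-1]}} .
\end{equation}
It shows that the polynomials $t_m$ are real and that
\begin{equation}\label{Tsys}
\frac{t_m^{[1]}t_m^{[-1]}}{t_0^{[m+1]}t_0^{[-m-1]}}=1+Y_m,\qquad
Y_m=\frac{t_{m-1}t_{m+1}}{t_0^{[m+1]}t_0^{[-m-1]}}=\frac{G_{m-1}G_{m+1}}{F^{[m+1]}F^{[-m-1]}} .
\end{equation}

For real $x$ the operator $x+\ii+2\ii\,\vec S\cdot\vec\sigma$ is normal with eigenvalues
$x\pm\ii(m+1)$. Hence $|t_m(x\pm\ii)|\le(m+1)|x+\ii(m+1)|^L$. Let $h_m$ be the Poisson
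integral in $\Sigma$ of the boundary values $h_m(x\pm\ii)=\log|x+\ii(m+1)|$. Then in $\Sigma$
\begin{equation}\label{bound}
|t_m|\le(m+1)e^{Lh_m},\qquad h_{m-1}+h_{m+1}=\log|x^2+(m+1)^2| .
\end{equation}
The second relation is checked on the boundary.

For a function $G$ depending on $L$ write $\tr G=\lim L^{-1}\log|G|$. Normalize $Q$ as the
product of $(x-\zeta)/\max(1,|\zeta|)$ over its roots. The kernel
$\log\bigl(|x-\zeta|/\max(1,|\zeta|)\bigr)$ is a continuous function of $\zeta$, vanishing at
infinity, with values in $L^1_{\rm loc}$ of the plane or of any line. So along a subsequence
\[
\tr Q=v(x):=\int\log\frac{|x-\zeta|}{\max(1,|\zeta|)}\,d\nu(\zeta)\le\nu(\CC)\log(1+|x|)
\]
almost everywhere in the plane and on each line $\Im x\in\ZZ$. By assumption
$\nu(\CC)<1/2$. In the same way we may suppose that all the limits $\tau_m=\tr{t_m}$ exist
and are subharmonic on $\CC$. The normalizing constants stay bounded by \eqref{bound} and
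because $t_m$ has leading coefficient $m+1$. The functions $v$ and $\tau_m$ are invariant
under $x\mapsto\bar x$.

\begin{lemma}\label{Ysmall}
For $m\ge1$ we have $\tr{Y_m}<0$ almost everywhere in $\Sigma$.
\end{lemma}
\begin{proof}
By \eqref{bound}, the functions $u_m=\tau_m-h_m$ are subharmonic and nonpositive in
$\Sigma$, and $\tr{Y_m}=u_{m-1}+u_{m+1}$. On the real line put
\[
w=\tfrac12(h_{m+1}-h_{m-1})-v^{[m+2]}+v^{[m]}.
\]
There $\tr{G_{m\pm1}}=u_{m\pm1}\pm w+\tr{F^{[m+1]}}$, while
$|G_{m+1}-G_{m-1}|\le2|F^{[m+1]}|$ by \eqref{fus}. Hence $u_{m+1}\le\max(-w,-2w)$ almost
everywhere on $\RR$. The formula
$\int_\RR\log\bigl|\frac{x+\ii a}{x+\ii b}\bigr|\,dx=\pi(|a|-|b|)$ gives
\[
\int_\RR w\,dx\ge\pi-2\pi\nu(\CC)>0 .
\]
So $u_{m+1}$ is not identically zero, and by the maximum principle it is negative in $\Sigma$.
\end{proof}

\begin{lemma}\label{top}
For almost every $x$ with $0<\Im x<1$ and all $m\ge0$,
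\[
\tr{G_m}=\tr{F^{[m]}}<\tr{F^{[m+2]}} .
\]
\end{lemma}
\begin{proof}
Put $d_m=G_m(x)$ for odd $m$, $d_m=G_m(x-\ii)$ for even $m$, and $d_{-1}=0$. Then
$d_m-d_{m-1}$ is $F^{[m]}(x)$ for odd $m$ and $F^{[-m]}(x-\ii)$ for even $m$. By
\eqref{Tsys}, the ratio
\[
\frac{d_{m-1}\,d_{m+1}}{(d_m-d_{m-1})(d_{m+1}-d_m)},\qquad m\ge1,
\]
equals $Y_m(x-\ii)$ or $Y_m(x)$. By Lemma~\ref{Ysmall} it is impossible that
$\tr{d_m}\le\min(\tr{d_{m-1}},\tr{d_{m+1}})$. So if the sequence $\tr{d_m}$ fails to
increase strictly at some step, it decreases from then on. This cannot happen, because
$\tr F\ge(1-2\nu(\CC))\log|x|-O(1)$ tends to $+\infty$. Hence $\tr{d_m}$ increases strictly
and equals $\tr{d_m-d_{m-1}}$. This is the assertion at $x$ for odd $m$. By conjugation it
is the assertion at $\bar x+\ii$ for even $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{th3}}

For $m\ge1$ the function $\tau_m^{[1]}-\tau_0^{[m+1]}$ is subharmonic in $\Sigma$. By
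\eqref{Tsys} and Lemma~\ref{Ysmall} it is odd under conjugation, so it is harmonic. By
Lemma~\ref{top},
\begin{equation}\label{dual}
\tau_m^{[1]}-\tau_0^{[m+1]}=v^{[-m]}-v^{[m]}
\end{equation}
almost everywhere in the lower half of $\Sigma$. Both sides are odd, so \eqref{dual} holds
almost everywhere in $\Sigma$. Taking Laplacians, we see that the restrictions of $\nu$ to
$\Sigma+\ii m$ and to $\Sigma-\ii m$ are translates of each other.

Since $\nu$ is invariant under conjugation, the bands $m-1<\Im x<m$ and $m<\Im x<m+1$ have
equal mass for every $m$. The total mass is finite, so all these bands have mass zero. Thus
$\nu$ is a sum of measures $\nu_k=\nu_{-k}$ on $\RR$, translated to the lines $\Im x=k$.

By \eqref{fus} with $m=1$ and the inequality in Lemma~\ref{top},
$\tau_1=\tau_0^{[1]}+v^{[-2]}-v$ for $\Im x>1$. As $\tau_1$ is subharmonic, the measures
\[
\rho_m=\nu_{m-1}-\nu_{m+1},\qquad m\ge1,
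\]
are nonnegative. The masses of the $\nu_k$ tend to zero, so
$\nu_k=\rho_{k+1}+\rho_{k+3}+\cdots$ for $k\ge0$. This is the decomposition into strings.

Substituting it into \eqref{dual}, we get for $0<\Im x<1$
\[
\tau_m(x)=\log|x+\ii m|+\sum_k\sum_{l=1}^{\min(m,k)}
\int\log\Bigl|\frac{x-\xi-\ii(m+k+2-2l)}{x-\xi+\ii(m+k-2l)}\Bigr|\,d\rho_k(\xi).
\]
The function $\tau_m$ is even in $\Im x$. Its Riesz measure on $\RR$ is therefore $1/\pi$
times its normal derivative from above, which is \eqref{holes}. It is nonnegative because
$\tau_m$ is subharmonic. Theorem~\ref{th3} is proved.\hfill$\square$

\begin{thebibliography}{KLWZ}
\bibitem[BDV]{BDV} O.~Babelon, H.~J.~de Vega, C.-M.~Viallet, Analysis of the Bethe ansatz equations of the XXZ model, \emph{Nucl. Phys. B} 220 (1983) 13.
\bibitem[BR]{BR} V.~Bazhanov, N.~Reshetikhin, Restricted solid-on-solid models connected with simply laced algebras and conformal field theory, \emph{J. Phys. A} 23 (1990) 1477.
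\bibitem[B]{B} H.~Bethe, Zur Theorie der Metalle I, \emph{Z. Phys.} 71 (1931) 205.
\bibitem[BCPS]{BCPS} A.~Borodin, I.~Corwin, L.~Petrov, T.~Sasamoto, Spectral theory for interacting particle systems solvable by coordinate Bethe ansatz, \emph{Comm. Math. Phys.} 339 (2015) 1167.
\bibitem[EKS]{EKS} F.~Essler, V.~Korepin, K.~Schoutens, Fine structure of the Bethe ansatz for the spin-1/2 Heisenberg XXX model, \emph{J. Phys. A} 25 (1992) 4115.
\bibitem[FKPR]{FKPR} L.~Frappat, S.~Khoroshkin, S.~Pakuliak, \'E.~Ragoucy, Bethe ansatz for the universal weight function, arXiv:0810.3135.
\bibitem[G]{G} M.~Gaudin, Thermodynamics of the Heisenberg--Ising ring for $\Delta\ge1$, \emph{Phys. Rev. Lett.} 26 (1971) 1301.
\bibitem[IQNB]{IQNB} E.~Ilievski, E.~Quinn, J.~De Nardis, M.~Brockmann, String-charge duality in integrable lattice models, \emph{J. Stat. Mech.} (2016) 063101.
\bibitem[KKR]{KKR} S.~Kerov, A.~Kirillov, N.~Reshetikhin, Combinatorics, the Bethe ansatz and representations of the symmetric group, \emph{J. Soviet Math.} 41 (1988) 916.
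\bibitem[KPT]{KPT} S.~Khoroshkin, S.~Pakuliak, V.~Tarasov, Off-shell Bethe vectors and Drinfeld currents, \emph{J. Geom. Phys.} 57 (2007) 1713.
\bibitem[KR]{KR} A.~Kirillov, N.~Reshetikhin, Exact solution of the integrable XXZ Heisenberg model with arbitrary spin I, \emph{J. Phys. A} 20 (1987) 1565.
\bibitem[Ko]{Ko} K.~K.~Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, \emph{Comm. Math. Phys.} 357 (2018) 1009.
\bibitem[KLWZ]{KLWZ} I.~Krichever, O.~Lipan, P.~Wiegmann, A.~Zabrodin, Quantum integrable models and discrete classical Hirota equations, \emph{Comm. Math. Phys.} 188 (1997) 267.
\bibitem[KLO]{KLO} A.~Kuniba, H.~Lyu, M.~Okado, Randomized box-ball systems, limit shape of rigged configurations and thermodynamic Bethe ansatz, \emph{Nucl. Phys. B} 937 (2018) 240.
\bibitem[KN]{KN} A.~Kuniba, T.~Nakanishi, The Bethe equation at $q=0$, the M\"obius inversion formula, and weight multiplicities, I: \emph{Progr. Math.} 191 (2000) 185; II: \emph{J. Algebra} 251 (2002) 577.
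\bibitem[KNS]{KNS} A.~Kuniba, T.~Nakanishi, J.~Suzuki, T-systems and Y-systems in integrable systems, arXiv:1010.1344.
\bibitem[LS]{LS} R.~Langlands, Y.~Saint-Aubin, Algebro-geometric aspects of the Bethe equations, \emph{Lecture Notes in Phys.} 447 (1995) 40.
\bibitem[MTV]{MTV} E.~Mukhin, V.~Tarasov, A.~Varchenko, Bethe algebra of homogeneous XXX Heisenberg model has simple spectrum, \emph{Comm. Math. Phys.} 288 (2009) 1.
\bibitem[RTV]{RTV} R.~Rim\'anyi, V.~Tarasov, A.~Varchenko, Trigonometric weight functions as K-theoretic stable envelope maps for the cotangent bundle of a flag variety, \emph{J. Geom. Phys.} 94 (2015) 81.
\bibitem[S]{S} B.~Sutherland, Low-lying eigenstates of the one-dimensional Heisenberg ferromagnet for any magnetization and momentum, \emph{Phys. Rev. Lett.} 74 (1995) 816.
\bibitem[T]{T} M.~Takahashi, One-dimensional Heisenberg model at finite temperature, \emph{Prog. Theor. Phys.} 46 (1971) 401.
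\bibitem[TW]{TW} A.~Tsvelick, P.~Wiegmann, Exact results in the theory of magnetic alloys, \emph{Adv. Phys.} 32 (1983) 453.
\bibitem[YY]{YY} C.~N.~Yang, C.~P.~Yang, One-dimensional chain of anisotropic spin-spin interactions I, \emph{Phys. Rev.} 150 (1966) 321.
\end{thebibliography}

\end{document}
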